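\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\A{{\mathcal A}}
\def\C{{\mathcal C}}
\def\EE{{\mathcal E}}
\def\G{{\mathcal G}}
\def\J{{\mathcal J}}
\def\LL{{\mathcal L}}
\def\RR{{\mathcal R}}
\def\T{{\mathcal T}}
\def\ind{{\mathbf 1}}
\def\eps{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Quenched folding of a randomly charged polymer.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a random walk on $\Z^d$ whose monomers carry centered i.i.d.\ charges, with an on-site repulsion between like charges. Our estimates are {\it quenched}: the charges are frozen. In dimension two or more, and at every temperature, we find the almost sure logarithmic asymptotics of the partition function, with an explicit constant, and we prove that the polymer collapses. All but $o(n)$ of its $n$ monomers fill a Euclidean ball of radius $\rho(n/\log n)^{1/(d+2)}$, with a deterministic profile. In dimension one there is no collapse: the span is comparable to the total charge, and the size exponent is $1/2$.
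\end{abstract}

{\em Running head}: Quenched folding of a polymer.

\section{Introduction}\label{sec-intro}
A charged polymer is built here from two independent ingredients, in any dimension $d\ge1$.
\begin{itemize}
\item[(i)] Its shape is a random walk $\{S(k),k\ge0\}$ on $\Z^d$, started at the origin, with law $\P_0$. As in Asselah~\cite{A-upper}, the steps are uniform on $\{0,\pm e_1,\dots,\pm e_d\}$.
\item[(ii)] Its charges $\{\eta(k),k\ge0\}$ are i.i.d.\ under a law $Q$. They have mean $0$ and variance $1$, and $E_Q[\exp(\lambda_0|\eta|)]<\infty$ for some $\lambda_0>0$.
\end{itemize}
For a chain of $n$ monomers, the {\it local times}, the {\it local charges} and the {\it total charge} are
\[
l_n(z)=\sum_{k<n}\ind\{S(k)=z\},\qquad q_n(z)=\sum_{k<n}\eta(k)\ind\{S(k)=z\},\qquad \Omega_n=\sum_{k<n}\eta(k).
\]
The range is $\RR_n=\{z:l_n(z)>0\}$, and the energy is
\[
H_n=\sum_{0\le i\ne j<n}\eta(i)\eta(j)\ind\{S(i)=S(j)\}=\|q_n\|_2^2-\sum_{k<n}\eta(k)^2 .
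\]
Once the charges are frozen, the last sum is a constant. The {\it quenched polymer measure} at inverse temperature $\beta>0$, which weights $\P_0$ by $\exp(-\beta H_n)$, is therefore
\[
P_n^\eta(\A)=\frac{Z_n(\A)}{Z_n},\qquad Z_n(\A)=\E_0\big[e^{-\beta\|q_n\|_2^2}\,\ind_\A\big],\qquad Z_n=\E_0\big[e^{-\beta\|q_n\|_2^2}\big].
\]
In this paper we ask whether the polymer folds, for a typical sequence of charges.

This is the question with which Kantor and Kardar~\cite{KK91} introduced the model, and the predictions disagree. Dimensional analysis (see the account in \cite{A-lower}) suggests a size $n^{2/3}$ when $d=1$, and random walk behaviour when $d\ge3$. An enumeration of one-dimensional ground states in \cite{KK91} gives the exponent $0.57$. For Coulomb interactions, Higgs and Joanny~\cite{HJ} predict that neutral chains collapse. Caravenna, den Hollander, P\'etr\'elis and Poisat~\cite[Section 1.1]{CHPP} expect the quenched polymer with centered charges to be subdiffusive, and list this as an open problem.

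Rigorous work has mostly concerned the {\it annealed} model, in which the charges are averaged together with the walk. Chen~\cite{chen} obtained moderate deviations for $H_n$, and Asselah~\cite{A-upper,A-lower} studied its upper and lower tails. The annealed phase diagram is the subject of \cite{CHPP,BHP}. The annealed collapse is described in \cite[Chapter 8]{denH}, on the basis of the work of Biskup and K\"onig~\cite{BK}. Quenched results are available when like charges attract~\cite{HKW}, for biased charges~\cite{CHPP}, and for a directed walk~\cite{DGH,poisat}. For the present model, we know of no earlier determination of the order of $\log Z_n$, or of the size of the polymer, in any dimension.

To state our results, set
\[
r_n=\Big(\frac{n}{\log n}\Big)^{\frac1{d+2}},\qquad s_n=\frac{n}{r_n^2}=r_n^d\log n=n^{\frac d{d+2}}(\log n)^{\frac2{d+2}} .
\]
Let $\omega_d$ be the volume of the unit ball of $\R^d$, and $\lambda_d$ the first Dirichlet eigenvalue of $-\Delta$ in this ball. The function
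\begin{equation}\label{def-Phi}
\Phi(r)=\frac{\lambda_d}{(2d+1)r^2}+\frac{\omega_dr^d}{d+2}
\end{equation}
has a unique minimizer $\rho$, and a minimum $\chi$, given by
\[
\rho=\Big(\frac{2(d+2)\lambda_d}{d(2d+1)\omega_d}\Big)^{\frac1{d+2}},\qquad \chi=\frac{\omega_d\rho^d}2 .
\]
Let $\varphi\ge0$ be the first Dirichlet eigenfunction of the centered ball of radius $\rho$, normalized in $L^2$ and extended by zero. For $x\in\Z^d$, let $\varphi_{n,x}$ be the function $z\mapsto\varphi((z-x)/r_n)$, normalized in $\ell^2(\Z^d)$.

\begin{theorem}\label{theo-fold}
Let $d\ge2$, $\beta>0$ and $\xi>0$. Then, $Q$-almost surely,
\begin{equation}\label{main-Z}
\lim_{n\to\infty}\frac1{s_n}\log Z_n=\lim_{n\to\infty}\frac1{s_n}\log\P_0\big(\|q_n\|_2^2\le\xi s_n\big)=-\chi .
\end{equation}
For every $\eps>0$ there is $c>0$ such that, $Q$-almost surely, for all large $n$,
\begin{equation}\label{main-shape}
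P_n^\eta\Big(\inf_{x\in\Z^d}\Big\|\frac{l_n}n-\varphi_{n,x}^2\Big\|_1>\eps\Big)\le e^{-cs_n}.
\end{equation}
The same statements hold for the closed chain, where $\P_0$ is conditioned on $S(n)=0$.
\end{theorem}

Thus, however high the temperature, all but $o(n)$ monomers lie in a ball of radius $\rho r_n$. In dimension one the range is an interval, and the answer is different.

\begin{theorem}\label{theo-one}
Let $d=1$ and $\beta>0$. There are $\kappa,C>0$ such that, $Q$-almost surely, for all large $n$ with $|\Omega_n|\ge n^{1/2-\kappa}$,
\begin{equation}\label{main-one}
\frac{|\Omega_n|}C\le-\log Z_n\le C|\Omega_n|,\qquad P_n^\eta\Big(\frac{|\Omega_n|}C\le|\RR_n|\le C|\Omega_n|\Big)\ge1-e^{-|\Omega_n|}.
\end{equation}
In particular, $|\RR_n|/\sqrt n$ and $\sqrt n/|\RR_n|$ are both tight under $E_Q[P_n^\eta(\cdot)]$.
\end{theorem}

For our walk, the subdiffusivity expected in \cite{CHPP} therefore holds for the bulk of the chain when $d\ge2$, and fails when $d=1$.

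\begin{remark}\label{rem-scope}
Theorem~\ref{theo-fold} does not locate the $o(n)$ exceptional monomers, and we do not obtain the end-to-end distance of the open chain. For the closed chain, every prescribed monomer is in the globule: $|S(k_n)|\le4\rho r_n$ with $Q$-averaged probability tending to one, for any sequence $k_n<n$. Indeed, call a monomer central if more than half of the monomers lie within distance $2\rho r_n$ of it. By \eqref{main-shape} and invariance under cyclic shifts, each monomer is central with probability $1-o(1)$. Two central monomers are at most $4\rho r_n$ apart.
\end{remark}

\begin{remark}\label{rem-halo}
When $d=2$, exceptional monomers do occur. The Cauchy--Schwarz inequality gives, in every dimension,
\begin{equation}\label{conserve}
\|q_n\|_2^2\ge\Omega_n^2/|\RR_n| .
\end{equation}
Since $\chi$ does not depend on $\beta$, comparing \eqref{main-Z} at $\beta$ and at $\beta/2$ shows that $\|q_n\|_2^2/s_n\to0$ under $P_n^\eta$. Hence $|\RR_n|/r_n^2\to\infty$ in probability. In the plane, the globule is accompanied by a dilute halo of much larger area.
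\end{remark}

\begin{remark}
In \cite{CHPP,BHP} the walk is not allowed to stay still. The even and odd sites then carry two separately conserved charges. We do not treat this variant.
\end{remark}

We now explain the two theorems informally. If the charges are averaged, a site visited $\ell$ times is nearly neutral with probability of order $\ell^{-1/2}$. Confining the walk to a ball of radius $r\,r_n$, and neutralizing all its sites, then costs $\exp(-\Phi(r)s_n)$. This is the annealed scenario of \cite{BK,denH}, and it gives an upper bound on $Z_n$.

The difficulty is the lower bound. With frozen charges, the walk alone has to solve about $r_n^d$ equations $q_n(z)\approx0$, at the optimal cost. It also cannot change their sum $\Omega_n$. Our main estimate says that this conservation law is the only obstruction. Let
\[
\LL_n(R)=\{S(n)=0,\ |S(k)|\le R\text{ for all }k\le n\},
\]
where $|\cdot|$ is the Euclidean norm. We call a sequence of events {\it very likely} if, for some $\kappa>0$, its probabilities exceed $1-\exp(-n^\kappa)$ for all large $n$.

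\begin{proposition}\label{prop-core}
{\rm(a)} Let $d\ge2$. There is $C$ such that, for every $\eps>0$, it is very likely under $Q$ that
\[
\P_0\Big(\LL_n(\rho r_n),\ \|q_n\|_2^2\le\eps s_n+C\,\Omega_n^2/r_n^d\Big)\ge e^{-(\chi+\eps)s_n}.
\]
{\rm(b)} Let $d=1$. There is $\kappa>0$ such that it is very likely under $Q$ that
\[
\P_0\Big(\LL_n(n^{1/3}),\ \|q_n\|_2^2\le n^{1/2-\kappa}+n^{-1/4}\Omega_n^2\Big)\ge\exp(-n^{1/2-\kappa}).
\]
\end{proposition}

The proof views the folded polymer as an electrical network. When $S(k-1)$ and $S(k+1)$ are neighbours, monomer $k$ may sit on either of them, and this choice moves its charge across an edge. Given the even monomers, these choices are independent. Up to constants, the cost of producing a prescribed current with them is its electrical energy. For $d\ge3$, the current which neutralizes a typical confined path has negligible energy. For $d\le2$ it does not, and we first remove the long wavelengths of $q_n$ with a vector balancing theorem from discrepancy theory.

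It remains to dispose of the total charge. The term $\Omega_n^2/r_n^d$ is negligible when $d\ge3$, but it is of order $s_n$ when $d=2$. In the plane, we expel unusually charged segments from the globule, fold each of them into a smaller globule, and iterate. When $d=1$, we cut the chain at the ladder times of $k\mapsto\Omega_k$, and fold each piece separately. The lengths of the pieces have tail exponent $1/2$, so the gain $\kappa$ in part (b) gives them a cost with finite mean. This recalls the necklace proposed by Kantor and Kardar~\cite{KK95} for Coulomb interactions. A similar cutting is used for the directed model in \cite{DGH,poisat}.

Section~\ref{sec-prel} gathers our tools, and Section~\ref{sec-core} proves Proposition~\ref{prop-core}. Theorem~\ref{theo-fold} is proved in Section~\ref{sec-fold}, the upper bound coming first, and Theorem~\ref{theo-one} is proved in Section~\ref{sec-one}. Arguments of a standard nature are deferred to the Appendix.

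\section{Preliminaries}\label{sec-prel}
The positive constants $c,C$ may change from line to line, and $a\asymp b$ means $cb\le a\le Cb$. We write $B(x,R)=\{z\in\Z^d:|z-x|\le R\}$, $\ind_z$ for the indicator of the site $z$, and $p$ for the transition kernel of the walk.

\subsection{Sums of independent variables}
The next two lemmas are proved in the Appendix.

\begin{lemma}\label{lem-hilbert}
For any finite family $(y_k)$ in a separable Hilbert space, and any $t\ge1$,
\[
Q\Big(\Big\|\sum_k\eta(k)y_k\Big\|^2>t^2\sum_k\|y_k\|^2\Big)\le Ce^{-ct}.
\]
\end{lemma}

\begin{lemma}\label{lem-signs}
For every $A>0$ there are $L,c>0$ with the following property. Let $X=\sum_k\eps_ka_k$, where the $\eps_k$ are independent uniform signs and $|a_k|\le A$. If $v=\sum_ka_k^2\ge L^2$ and $|x|\le v/(2A)$, then
\[
P(|X-x|\le L)\ge c\,v^{-1/2}\exp(-2x^2/v).
\]
\end{lemma}

We also use Chernoff's bounds. Let $Y$ be a sum of independent variables with values in $[0,b]$. If $E[Y]\le m$, then $P(Y\ge2m)\le e^{-m/(3b)}$. If $E[Y]\ge m$, then $P(Y\le m/2)\le e^{-m/(8b)}$.

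\subsection{On a balancing property}
Bansal, Dadush, Garg and Lovett~\cite{BDGL} proved the following form of a theorem of Banaszczyk~\cite{bana}. {\it If $v_1,\dots,v_M$ are vectors of Euclidean norm at most one, there are random signs $\eps_1,\dots,\eps_M$ such that, for every vector $\zeta$,}
\begin{equation}\label{GS}
E\Big[\exp\Big\langle\zeta,\sum_b\eps_bv_b\Big\rangle\Big]\le\exp(20\|\zeta\|^2).
\end{equation}
We need to choose among $K$ options, and to control all other additive quantities at the same time. For the latter we append basis vectors, as in \cite{HSSZ}. Given an array $w=(w_{b,a})_{b\le M,\,a\le K}$ and a {\it selection} $b\mapsto a(b)$, set
\[
\bar w=\frac1K\sum_{b,a}w_{b,a},\qquad w^*=\sum_bw_{b,a(b)}-\bar w .
\]

\begin{lemma}\label{lem-select}
Let $K\ge2$ be a power of $2$. Let $y_{b,a}$ be vectors of norm at most $r$ in a Euclidean space of dimension $D$. There is a random selection such that $E\|y^*\|^2\le CDr^2\log K$ and, for every real array $w$,
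\begin{equation}\label{select-sub}
E[\exp(w^*)]\le\exp\Big(C\log K\sum_{b,a}w_{b,a}^2\Big).
\end{equation}
In particular, $E\|w^*\|^2\le C\log K\sum_{b,a}\|w_{b,a}\|^2$ for every vector-valued array $w$.
\end{lemma}

\begin{proof}
We may assume $r>0$. We proceed in $\log_2K$ rounds, each $b$ starting with all $K$ options. In a round, split the remaining options of each $b$ into two halves. Let $\Delta_b(w)$ be half the difference of the averages of $w_{b,\cdot}$ over these halves. Apply \eqref{GS} to $v_b=(\Delta_b(y)/r,e_b)/\sqrt2$, where $(e_b)$ is the canonical basis of $\R^M$, and keep the half indicated by $\eps_b$.

The average of $w_{b,\cdot}$ over the remaining options changes by $\eps_b\Delta_b(w)$. Hence $w^*$ is the sum over the rounds of $\sum_b\eps_b\Delta_b(w)$. Given the previous rounds, this increment has exponential moment at most $\exp(40\sum_b\Delta_b(w)^2)$, and $\Delta_b(w)^2\le\sum_aw_{b,a}^2$. This proves \eqref{select-sub}. In the same way, $E[\exp\langle\zeta,y^*\rangle]\le\exp(40r^2\|\zeta\|^2\log_2K)$. The bounds on second moments follow coordinate by coordinate.
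\end{proof}

\subsection{On loops in a ball}
Let $B=B(0,R)$, and let $p_B$ be the restriction of $p$ to $B\times B$. Let $\mu$ be its top eigenvalue, and $\psi>0$ the corresponding eigenfunction, with $\|\psi\|_2=1$. Set
\[
\delta(z)=R+1-|z|,\qquad\tau=\lceil R^{\max(d,2)}\log^2R\rceil .
\]
The following lemma is proved in the Appendix.

\begin{lemma}\label{lem-loop}
As $R\to\infty$,
\begin{equation}\label{psi}
1-\mu\sim\frac{\lambda_d}{(2d+1)R^2},\qquad\psi(z)\asymp R^{-d/2-1}\delta(z)\quad\text{uniformly on }B.
\end{equation}
For $R$ large and $t\ge4\tau$, let $\P^t=\P_0(\cdot\,|\,\LL_t(R))$ and $m_k(z)=\P^t(S(k)=z)$.
\begin{itemize}
\item[(i)] $\P_0(\LL_t(R))\ge c\mu^tR^{-d}$.
\item[(ii)] If $\tau<k<t-\tau$, then $|m_k-\psi^2|\le\psi^2/R$, and for neighbours $x,y\in B$,
\[
\P^t(S(k-1)=x,\,S(k+1)=y)\ge c\psi^2(x).
\]
The sum of $m_k(z)$ over the other $k\in[0,t]$ is at most $C\tau\psi^2(z)$.
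\item[(iii)] $\P^t(l_t(z)>a\,tR^{-d})\le CR^de^{-ca}$ for all $a\ge1$ and $z\in B$.
\end{itemize}
\end{lemma}

\section{Proof of Proposition~\ref{prop-core}.}\label{sec-core}
\subsection{The scales}
Fix $0<\gamma\le1/(30(d+4))$, put $u=n^\gamma$, and set
\[
\begin{array}{llll}
R=\rho r_n,&\Sigma=s_n,&\theta=\gamma,&\text{if }d\ge2,\\
R=n^{1/4}u^{1/12},\quad&\Sigma=R^2,\quad&\theta=1/u,\quad&\text{if }d=1.
\end{array}
\]
In this section the constants $c,C$ do not depend on $\gamma$, whereas $n$ is taken large depending on $\gamma$. We shall prove that, very likely under $Q$,
\begin{equation}\label{core}
\P_0\Big(\LL_n(R),\ \|q_n\|_2^2\le C\theta^{1/3}\Sigma+C\frac{\Omega_n^2}{R^d}\Big)\ge\mu^n\Big(\frac{|B|}n\Big)^{|B|/2}e^{-C\theta^{1/3}\Sigma}.
\end{equation}
This implies the proposition. When $d\ge2$, \eqref{psi} shows that the product of the first two factors on the right is $\exp(-(\Phi(\rho)+o(1))s_n)$, and we take $\gamma$ small. When $d=1$, we have $n/R^2=\theta^{1/3}\Sigma=n^{1/2-\gamma/6}$, while $|B|\log n$ is of smaller order.

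We shall cut time into $M$ blocks of length about $T$, where
\[
T=2\lceil uR^{\max(d,2)}\rceil,\qquad M=\lfloor n/T\rfloor .
\]
The typical local time of one block is $G=TR^{-d}$. That of the whole chain is
\[
\pi(z)=n\psi^2(z)\asymp nR^{-d-2}\delta(z)^2 .
\]
Let $B^*=\{z:\delta(z)\ge R^{1/4}\}$. In all dimensions $R\ge u^{30}$ and $M\ge R^2u^{-2}$, and $\pi\ge cGMR^{-3/2}$ on $B^*$. Also, $M\le C\Sigma/u$. Therefore
\begin{equation}\label{scales}
M\ge u^{12},\qquad\pi\ge u^{12}G\ \text{ on }B^*,\qquad M\log n+|B|\le\theta^{1/3}\Sigma .
\end{equation}

\subsection{On transporting charges}
We orient the edges as $e=(x,y)$ with $y-x\in\{e_1,\dots,e_d\}$, and we put $\pi_e=\pi(x)$. A {\it flow} on a set of edges $\EE$ is a vector $J\in\R^\EE$. Its divergence is $\dv J=\sum_{e=(x,y)}J_e(\ind_x-\ind_y)$.

\begin{lemma}\label{lem-flow}
There are a set $\EE$ of edges of $B^*$, and linear maps $j:\R^B\to\R^\EE$ and $\Pi:\R^B\to\R^B$, such that
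\begin{equation}\label{flow-1}
\dv j(f)=f-\Pi f\ \text{ if }\sum_zf(z)=0,\qquad\sum_z\pi(z)j_e(\ind_z)^2\le CG\pi_e\ \text{ for }e\in\EE,
\end{equation}
and $j(\ind_z)=0$ for $z\notin B^*$. Moreover, the map
\[
\Lambda f=\big((j_e(f)/\sqrt{\pi_e})_{e\in\EE},\ \Pi f\big)\in\R^\EE\times\R^B
\]
is a sum $\Lambda_1+\Lambda_2$ of two linear maps, with
\begin{gather}
\sum_z\pi(z)\|\Lambda\ind_z\|^2\le C\Sigma,\qquad\sum_z\pi(z)\|\Lambda_1\ind_z\|^2\le C\theta\Sigma,\label{flow-2}\\
\rank(\Lambda_2)\;T\,\max_z\|\Lambda_2\ind_z\|^2\le u^{-4}\Sigma.\label{flow-3}
\end{gather}
\end{lemma}

\begin{proof}
\underline{Case $d\ge2$.} We use a dyadic transport, as in the matching problem~\cite{AKT}. Call {\it cells} the maximal dyadic cubes $\C$ whose side $h$ satisfies $R^{1/4}\le h\le\min_\C\delta$. They are disjoint subsets of $B^*$, and they cover $\{\delta\ge CR^{1/4}\}$. By maximality, $\delta\asymp h$ on a cell of side $h$, so that $\pi\asymp h^2\log n$ there. Let $\EE$ be the set of edges with both ends in the same cell.

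If $z\in B$ lies in no cell, set $j(\ind_z)=0$ and $\Pi\ind_z=\ind_z$. These sites contribute at most $CR^{d-1/4}\log n\le R^d$ to the first sum in \eqref{flow-2}.

If $z$ lies in a cell of side $h$, let $\Pi\ind_z$ be the uniform probability on this cell. Let $\C_i(z)$ be the dyadic cube of side $2^i$ containing $z$. We move the uniform probability on $\C_i(z)$ to that on $\C_{i+1}(z)$ by doubling one side at a time, the mass travelling along lines parallel to that side. This defines a flow $j_i^z$, supported in $\C_{i+1}(z)$, bounded by $2^{-i(d-1)}$, and depending on $z$ only through $\C_i(z)$. Set $j(\ind_z)=\sum_{2^i<h}j_i^z$. Then $\dv j(f)=f-\Pi f$ for all $f$. For any set $I$ of scales,
\begin{equation}\label{flow-4}
\Big\|\sum_{i\in I}j_i^z\Big\|^2\le C\sum_{i\in I}\sum_{i'\ge i}2^{id}\,2^{-(i+i')(d-1)}\le C\sum_{i\in I}2^{-i(d-2)} .
\end{equation}
For a fixed $e$, at most $2^{(i+1)d}$ sites $z$ have $j_i^z(e)\ne0$. The same computation thus gives $\sum_zj_e(\ind_z)^2\le C\log n\le CG$, which proves \eqref{flow-1}.

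When $d\ge3$, \eqref{flow-4} gives $\pi(z)\|\Lambda\ind_z\|^2\le C+Ch^{2-d}\log n\le C$ on cells. The first sum in \eqref{flow-2} is then $O(R^d)=o(\Sigma)$, and we take $\Lambda_2=0$.

When $d=2$, we get $\pi(z)\|\Lambda\ind_z\|^2\le C\log n$ on cells, which yields the first bound in \eqref{flow-2}. Call a cell large if $h\ge R/\log n$. For $z$ in a large cell, let $\Lambda_2\ind_z$ be the part of $\Lambda\ind_z$ made of $\Pi\ind_z$ and of the flows $j_i^z$ with $2^i\ge u^3$. For all other $z$, let $\Lambda_2\ind_z=0$. On large cells, \eqref{flow-4} gives $\pi(z)\|\Lambda_1\ind_z\|^2\le C\gamma\log n$. The other cells cover $O(R^2/\log n)$ sites. This proves the second bound in \eqref{flow-2}. Finally, $z\mapsto\Lambda_2\ind_z$ is constant on the dyadic squares with side in $[u^3,2u^3)$, so $\rank(\Lambda_2)\le CR^2u^{-6}$. Since $\|\Lambda_2\ind_z\|^2\le CR^{-2}\log^2n$, \eqref{flow-3} follows.

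\underline{Case $d=1$.} Let $\EE$ consist of all edges of $B^*$. For $z\in B^*$, let $j(\ind_z)$ be the unit flow from $z$ to $0$, and $\Pi\ind_z=0$. For $z\notin B^*$, let $j(\ind_z)=0$ and $\Pi\ind_z=\ind_z-\ind_0$. If $e$ lies between $0$ and $z$, then $\pi(z)\le C\pi_e$. Since $R\le G$, this gives \eqref{flow-1}. It also gives $\pi(z)\|\Lambda\ind_z\|^2\le CR$ on $B^*$. The sites outside $B^*$ contribute at most $CnR^{-9/4}\le R^2/u$ to the first sum in \eqref{flow-2}, which is therefore $O(R^2)$.

Let $r=\lceil R/u\rceil$. For $z\in B^*$, let $z'$ be the closest point to $z$ among the multiples of $r$ which lie between $0$ and $z$ and satisfy $\delta(z')\ge r$. Set $\Lambda_2\ind_z=\Lambda\ind_{z'}$ on $B^*$, and $\Lambda_2\ind_z=0$ elsewhere. As $|z-z'|\le2r$, we have $\pi(z)\|\Lambda_1\ind_z\|^2\le Cr$ on $B^*$, and \eqref{flow-2} follows. Also, $\rank(\Lambda_2)\le Cu$ and $\|\Lambda\ind_{z'}\|^2\le CR^3/(nr)$. So the left side of \eqref{flow-3} is at most $Cu^2\Sigma/M$, and we conclude by \eqref{scales}.
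\end{proof}

\subsection{Neutralizing a good path}
Consider a path in $\LL_n(R)$. For $e=(x,y)\in\EE$, let
\[
\T_e=\big\{k<n\text{ odd}:\ \{S(k-1),S(k+1)\}=\{x,y\}\big\}.
\]
For $k\in\T_e$, the site $S(k)$ is $x$ or $y$, and we set $\eps_k=1$ or $\eps_k=-1$ accordingly. The {\it class} of the path is the set of paths obtained by changing these signs. The classes form a partition of $\LL_n(R)$. Under $\P_0$, given the class, the signs are independent and uniform.

Let $\nu_k$ be the law of $S(k)$ given the class. It equals $(\ind_x+\ind_y)/2$ if $k\in\T_{(x,y)}$, and $\ind_{S(k)}$ if $k$ lies in no $\T_e$. Note that $\sum_{k<n}\nu_k\le2l_n$. Fix $A$ with $E_Q[\eta^2\ind\{|\eta|\le A\}]\ge1/2$, and define
\begin{equation}\label{def-f}
f=\sum_{k<n}\eta(k)(\nu_k-\psi^2),\quad v_e=\sum_{k\in\T_e}\eta(k)^2,\quad v_e'=\sum_{k\in\T_e}\eta(k)^2\ind\{|\eta(k)|\le A\}.
\end{equation}
These quantities depend on the path only through its class. The signs produce the current $J_e=\frac12\sum_{k\in\T_e}\eps_k\eta(k)$. Since $f$ has sum zero, \eqref{flow-1} gives
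\begin{equation}\label{decomp}
q_n=\Omega_n\psi^2+f+\dv J=\Omega_n\psi^2+\Pi f+\dv\big(J+j(f)\big).
\end{equation}
Given the charges and a constant $C_1$, we call a path, or its class, {\it good} if
\begin{equation}\label{good}
\|\Lambda f\|^2\le C_1\theta^{1/3}\Sigma,\qquad\frac{\pi_e}{C_1}\le v_e'\le v_e\le C_1\pi_e,\qquad|j_e(f)|\le\frac{2\pi_e}u\qquad(e\in\EE).
\end{equation}

\begin{lemma}\label{lem-neutral}
Under $\P_0$ conditioned on any good class, the bound on $\|q_n\|_2^2$ in \eqref{core} holds with probability at least $(|B|/n)^{|B|/2}\exp(-C\theta^{1/3}\Sigma)$. Here $C$ depends on $C_1$.
\end{lemma}

\begin{proof}
The $J_e$ are independent. By Chebyshev's inequality, the charges larger than $A$ in modulus contribute at most $\sqrt{v_e}$ to $|J_e|$, with probability at least $3/4$. Condition on their signs, and apply Lemma~\ref{lem-signs} to the other charges. This gives
\[
P(|J_e-x|\le L)\ge c\,\pi_e^{-1/2}\exp(-Cx^2/\pi_e)\qquad\text{for }|x|\le3\pi_e/u .
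\]
Let the $U_e$ be uniform on $[-L,L]$, and let $W_e,W_e'$ be uniform on $[0,\sqrt{\pi_e}]$, all independent of each other and of the signs. On $[-\sqrt{\pi_e},\sqrt{\pi_e}]$, the density of $J_e+j_e(f)+U_e$ is at least $c\,\pi_e^{-1/2}\exp(-Cj_e(f)^2/\pi_e)$. The density of $W_e-W_e'$ is supported in this interval and bounded by $\pi_e^{-1/2}$. Taking the product over the edges, we obtain
\begin{equation}\label{compare}
P\big(\|\dv(J+j(f)+U)\|_\infty\le1\big)\ge e^{-C|B|-C\|\Lambda f\|^2}\,P\big(\|\dv W-\dv W'\|_\infty\le1\big).
\end{equation}
We bound the last probability by the pigeonhole argument of partial colouring~\cite{beck}. We have $\|\dv W\|_2^2\le C\sum_e\pi_e\le Cn$. Since $|B|\le n$, a comparison of volumes shows that a ball of radius $\sqrt{Cn}$ in $\R^B$ meets at most $(C'n/|B|)^{|B|/2}$ unit lattice cubes. By the Cauchy--Schwarz inequality, the i.i.d.\ vectors $\dv W$ and $\dv W'$ fall in the same cube with probability at least the inverse of this number.

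On the event on the left of \eqref{compare}, we have $\|\dv(J+j(f))\|_\infty\le C$. Then \eqref{decomp} and \eqref{psi} give $\|q_n\|_2^2\le C(\Omega_n^2R^{-d}+\|\Lambda f\|^2+|B|)$. We conclude with \eqref{good} and \eqref{scales}.
\end{proof}

\subsection{Producing good paths}
In view of \eqref{scales} and Lemma~\ref{lem-neutral}, the next lemma completes the proof of \eqref{core}.

\begin{lemma}\label{lem-good}
There is $C_1$, independent of $\gamma$, such that very likely under $Q$, the good paths have $\P_0$-probability at least $\mu^nn^{-CM}$.
\end{lemma}

\begin{proof}
Cut $[0,n)$ into consecutive blocks $I_1,\dots,I_M$. All have length $T$, except the last, whose length lies in $[T,2T)$. Let $K$ be the power of $2$ in $[\theta^{-1/3},2\theta^{-1/3})$. For $b\le M$ and $a\le K$, sample a loop with law $\P^{|I_b|}$, independently of the other loops and of the charges. We write $\mathbf E$ for the average at fixed charges.

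Any selection $b\mapsto a(b)$ defines a path in $\LL_n(R)$, by concatenation. Since $T$ is even, the local times and the quantities \eqref{def-f} are sums of contributions of the selected loops. We denote by $l_{b,a}$, $X_{b,a}$, $v_{e,b,a}$ and $v'_{e,b,a}$ the contributions of the loop $(b,a)$ to $l_n$, $f$, $v_e$ and $v_e'$.

\medskip\noindent{\bf Step 1: Bounds at each edge.}
We claim that the following event $\G$ is very likely under the joint law of charges and loops. For all $k<n$, $b\le M$, $a\le K$ and $e\in\EE$,
\begin{gather}
|\eta(k)|\le u,\qquad\|l_{b,a}\|_\infty\le uG,\label{A1}\\
\sum_bl_{b,a}\le C\pi\ \text{ on }B^*,\qquad c\pi_e\le\sum_bv'_{e,b,a}\le\sum_bv_{e,b,a}\le C\pi_e,\label{A2}\\
\Big(\sum_bj_e(X_{b,a})\Big)^2+\sum_bj_e(X_{b,a})^2\le Cu^2G\pi_e,\label{A3}\\
\rank(\Lambda_2)\,\|\Lambda_2X_{b,a}\|^2\le Cu^{-2}\Sigma.\label{A4}
\end{gather}
There are polynomially many conditions, so we may treat them one at a time.

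The bounds \eqref{A1} follow from the exponential moment of $\eta$ and from Lemma~\ref{lem-loop}(iii). They imply that each summand in \eqref{A2} is at most $2u^3G$. For fixed $a$, these summands are independent in $b$. By Lemma~\ref{lem-loop}(ii), the expectations of the sums obey the inequalities \eqref{A2}. Truncate the summands at $2u^3G$. This can only lower the expectations, and it lowers that of $\sum_bv'_{e,b,a}$ by $o(1)$, because this sum is bounded by $A^2n$. Chernoff's bounds and \eqref{scales} now give \eqref{A2}.

Next, fix loops satisfying the first bound of \eqref{A2}, and fix $a$. Jensen's inequality, the bound $\sum_k\nu_k\le2l_n$ and Lemma~\ref{lem-flow} give
\[
\sum_{k<n}j_e(\nu_k-\psi^2)^2\le C\sum_z\pi(z)j_e(\ind_z)^2\le CG\pi_e .
\]
Apply Lemma~\ref{lem-hilbert} with $t=u$, to each block and to the whole chain. This yields \eqref{A3}. Since $\|\Lambda_2(\nu_k-\psi^2)\|\le2\max_z\|\Lambda_2\ind_z\|$, the same lemma and \eqref{flow-3} yield \eqref{A4}.

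\medskip\noindent{\bf Step 2: Bounds on the electrical energy.}
We claim that, very likely under $Q$,
\begin{equation}\label{A5}
\begin{gathered}
\sum_b\mathbf E\|\Lambda X_{b,1}\|^2\le C\Sigma,\qquad\sum_b\mathbf E\|\Lambda_1X_{b,1}\|^2\le C\theta\Sigma,\\
\Big\|\Lambda\sum_b\mathbf E X_{b,1}\Big\|^2\le u^{-1/2}\Sigma .
\end{gathered}
\end{equation}
Let $m_k$ be the law of $S(k)$ for the path made of the loops $(b,1)$. The law of a loop is invariant under changes of signs, so $\mathbf E\nu_k=m_k$. The variables $Y_b=\mathbf E\|\Lambda X_{b,1}\|^2$ are independent under $Q$. By Jensen's inequality, Lemma~\ref{lem-loop}(ii) and \eqref{flow-2},
\[
E_Q[Y_b]=\sum_{k\in I_b}\mathbf E\|\Lambda(\nu_k-\psi^2)\|^2\le2\sum_{k\in I_b}\sum_z(m_k(z)+\psi^2(z))\|\Lambda\ind_z\|^2\le\frac{C\Sigma}M .
\]
Apply Lemma~\ref{lem-hilbert} in the Hilbert space of vector-valued functions of the loop. It shows that, very likely, $Y_b\le Cu^2\Sigma/M$ for all $b$. Truncation and Chernoff's bound give the first inequality in \eqref{A5}, since $M\ge u^{12}$. The second is proved in the same way.

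For the third, we have $\sum_b\mathbf EX_{b,1}=\sum_k\eta(k)(m_k-\psi^2)$. We separate the times within $\tau$ of the end points of a block from the others. Lemma~\ref{lem-loop}(ii) gives
\[
\sum_{k<n}\|\Lambda(m_k-\psi^2)\|^2\le C\Big(\frac\tau T+\frac1{R^2}\Big)\sum_z\pi(z)\|\Lambda\ind_z\|^2\le\frac{C\log^2n}u\,\Sigma .
\]
We conclude by Lemma~\ref{lem-hilbert} with $t=u^{1/5}$.

\medskip\noindent{\bf Step 3: The selection.}
Fix charges for which \eqref{A5} holds, and for which $\G$ has conditional probability at least $9/10$. By Steps 1 and 2 and Markov's inequality, such charges are very likely. Given the loops, choose a selection by applying Lemma~\ref{lem-select} to $y_{b,a}=\Lambda_2X_{b,a}$, in the image of $\Lambda_2$. From now on, $\mathbf E$ also averages over this choice.

The selected path has $f=\bar X+X^*$. The loops are independent, so \eqref{A5} gives
\[
\mathbf E\|\Lambda\bar X\|^2\le(u^{-1/2}+C/K)\Sigma .
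\]
By Lemma~\ref{lem-select}, \eqref{A5} and \eqref{A4},
\[
\mathbf E\|\Lambda_1X^*\|^2\le CK\log K\;\theta\Sigma,\qquad\mathbf E\big[\|\Lambda_2X^*\|^2\ind_\G\big]\le Cu^{-2}\Sigma\log K .
\]
With our choice of $K$, these three bounds give $\mathbf E[\|\Lambda f\|^2\ind_\G]\le C\theta^{1/3}\Sigma$.

Now let $w$ be one of the arrays $v_{e,b,a}$, $v'_{e,b,a}$ or $j_e(X_{b,a})$. On $\G$, we have
\[
\sum_{b,a}w_{b,a}^2\le CKu^3G\pi_e\le Cu^{-8}\pi_e^2 .
\]
By \eqref{select-sub}, $|w^*|\le\pi_e/u$ except with probability $\exp(-u)$. The averages $\bar w$ of the first two arrays are controlled by \eqref{A2}. That of the third is at most $Cu^{-5}\pi_e$ in modulus, by \eqref{A3} and \eqref{scales}. Hence, for a large constant $C_1$, the selected path is good with probability at least $1/2$.

The selected path is one of $K^M$ concatenations. Each of them has the law $\P_0$ conditioned on an event of probability $\prod_b\P_0(\LL_{|I_b|}(R))$. A union bound and Lemma~\ref{lem-loop}(i) give
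\[
\P_0(\text{good})\ge\tfrac12K^{-M}\prod_b\P_0(\LL_{|I_b|}(R))\ge\mu^nn^{-CM}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{theo-fold}.}\label{sec-fold}
Let $\A_\eps$ be the event in \eqref{main-shape}. In Section~\ref{sec-ub} we show that, for some $c=c(\eps)>0$ and all large $n$,
\begin{equation}\label{UB}
E_Q[Z_n]\le e^{-(\chi-o(1))s_n},\qquad E_Q[Z_n(\A_\eps)]\le e^{-(\chi+c)s_n}.
\end{equation}
By Markov's inequality and the Borel--Cantelli lemma, these bounds hold almost surely for large $n$ without $E_Q$, up to a factor $n^2$. In Section~\ref{sec-lb} we show that for every $\eps\in(0,1)$, almost surely, for all large $n$,
\begin{equation}\label{LB}
\P_0\big(S(n)=0,\ \|q_n\|_2^2\le5\eps s_n\big)\ge e^{-(\chi+3\eps)s_n}.
\end{equation}
Together they give the asymptotics of $Z_n$, and \eqref{main-shape}. For the second limit in \eqref{main-Z}, we use also $\P_0(\|q_n\|_2^2\le\xi s_n)\le e^{\beta\xi s_n}Z_n$, along a sequence $\beta\to0$. The closed chain is covered as well, since $\P_0(S(n)=0)\asymp n^{-d/2}$.

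\subsection{Upper bound}\label{sec-ub}
The annealed estimate \eqref{UB} belongs to the circle of ideas of \cite{DV,bolthausen,BK}; see also \cite[Chapter 8]{denH}. We give a direct proof. For a finite $D\subset\Z^d$, and $g\ge0$ with $\|g\|_2=1$, set
\[
\J_n(D,g)=r_n^2\langle g,(1-p)g\rangle+\sqrt{\log n}\;\|\ind_{D^c}g\|_2^2+\frac{|D|}{(d+2)r_n^d}.
\]
Let $x(D)\in\Z^d$ minimize $|D\triangle B(x,\rho r_n)|$. The following lemma is proved in the Appendix.

\begin{lemma}\label{lem-var}
We have $\liminf_n\inf_{D,g}\J_n(D,g)\ge\chi$. For every $\eps>0$ there is $t>0$ such that, for large $n$, $\J_n(D,g)\le\chi+t$ implies $\|g^2-\varphi_{n,x(D)}^2\|_1\le\eps/4$.
\end{lemma}

\paragraph{Step 1: Averaging the charges.}
Let $\phi(k)=E_Q[\exp(-\beta\Omega_k^2)]$. For $k\ge1$ we have $\phi(k)<1$, and the Berry--Esseen theorem gives $\phi(k)\le C/\sqrt k$. Thus, for some $c_\beta>0$,
\begin{equation}\label{anneal}
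E_Q\big[e^{-\beta\|q_n\|_2^2}\big]=\prod_{z\in\RR_n}\phi(l_n(z)),\qquad\phi(k)\le\min(e^{-c_\beta},C/\sqrt k).
\end{equation}
Let $D_n=\{z:l_n(z)\ge r_n^2/\log n\}$. Each site of $D_n$ contributes a factor at most $n^{-1/(d+2)+o(1)}$. For a large constant $A$, the paths with $|\RR_n|>As_n$ or $|D_n|>Ar_n^d$ therefore contribute at most $e^{-(\chi+1)s_n}$, and we discard them. The remaining paths satisfy
\begin{equation}\label{outside}
l_n(D_n^c)\le An/\log n .
\end{equation}

\paragraph{Step 2: Counting the sets $D_n$.}
The range is connected and contains $0$, so it is covered by a nearest-neighbour path from $0$ of length at most $2As_n$. Record the position of this path every $\lceil\log n\rceil$ steps. This gives $O(r_n^d)$ points, with $O(\log^dn)$ choices for each. The set $D_n$ consists of at most $Ar_n^d$ of the $O(r_n^d\log^dn)$ sites within distance $\lceil\log n\rceil$ of these points. Hence $D_n$ takes at most $\exp(Cr_n^d\log\log n)=e^{o(s_n)}$ values, and we may fix $D_n=D$.

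Write $x=x(D)$, and $\varphi_{n,x}^2(F)=\sum_{z\in F}\varphi_{n,x}^2(z)$. On $\A_\eps$ there is $F\subset B(x,\rho r_n)$ with
\begin{equation}\label{deficit}
l_n(F)/n\le\varphi_{n,x}^2(F)-\eps/2 .
\end{equation}
There are $e^{o(s_n)}$ such sets, so we may fix $F$ too.

\paragraph{Step 3: A spectral bound.}
For a bounded $V\ge0$, the norm of the symmetric operator $e^{-V/2}pe^{-V/2}$ is the supremum of $\langle g,pg\rangle/\langle e^V,g^2\rangle$ over $g\ge0$ with $\|g\|_2=1$. The walk stays in $[-n,n]^d$, so Jensen's inequality gives
\[
\E_0\big[e^{-\langle V,l_n\rangle}\big]\le(2n+1)^{d/2}\exp\Big(-(n-1)\inf_g\big\{\langle g,(1-p)g\rangle+\langle V,g^2\rangle\big\}\Big).
\]
Take $V=r_n^{-2}(\sqrt{\log n}\,\ind_{D^c}+t\ind_F)$ with $t\ge0$. Under \eqref{outside} and \eqref{deficit},
\[
\langle V,l_n\rangle\le s_n\big(t\varphi_{n,x}^2(F)-t\eps/2+o(1)\big).
\]
By Chebyshev's inequality and Step 1, the corresponding paths contribute at most
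\[
\exp\Big(-s_n\Big[\inf_g\big\{\J_n(D,g)+t\big(g^2(F)-\varphi_{n,x}^2(F)\big)\big\}+\frac{t\eps}2-o(1)\Big]\Big).
\]
With $t=0$, \eqref{deficit} is not needed, and Lemma~\ref{lem-var} gives the first bound in \eqref{UB}. Now take the $t$ of Lemma~\ref{lem-var}. The expression in braces is at least $\chi$ if $\J_n(D,g)>\chi+t$, and at least $\chi-t\eps/4-o(1)$ otherwise. This gives the second bound in \eqref{UB}.

\subsection{Lower bound}\label{sec-lb}
\noindent\underline{Case $d\ge3$.}
By the law of the iterated logarithm, $\Omega_n^2/r_n^d=o(s_n)$ almost surely. Thus \eqref{LB} follows from Proposition~\ref{prop-core}(a) and the Borel--Cantelli lemma.

\medskip\noindent\underline{Case $d=2$.}
Here $s_n=\sqrt{n\log n}$. Fix $\eps\in(0,1)$. We call a finite string of charges a {\it word}. A word of length $n$ is {\it $\Gamma$-foldable} if
\[
\P_0\Big(\LL_n(n^{1/3}),\ \|q_n\|_2\le2\sqrt{\eps s_n}+\Gamma\sqrt{|\Omega_n|}\Big)\ge\exp\big(-(\chi+2\eps)s_n-\Gamma|\Omega_n|\big).
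\]

\begin{lemma}\label{lem-halo}
There is $C=C(\eps)$ such that, for large $n$, a word of length $n$ is $(C\log\log n)$-foldable with $Q$-probability at least $1-n^{-2}$.
\end{lemma}

This implies \eqref{LB}, because $(\log\log n)^2|\Omega_n|=o(s_n)$ almost surely.

\begin{proof}
Say that $\Gamma\ge0$ {\it works at $n$} if a word of length $n$ is $\Gamma$-foldable with probability at least $1-n^{-2}$. Let $\exp(-n^\kappa)$ bound the probability of failure in Proposition~\ref{prop-core}(a). Since $|\Omega_n|\le n$ very likely, that proposition shows that $C\sqrt n$ works at every large $n$. Set $\alpha=\min(\kappa/2,1/20)$ and $m=\lfloor n^{1-\alpha}\rfloor$. It is enough to find $n_0$ and $C_0$ such that, for all $n\ge n_0$ and all $\Gamma$,
\[
\Gamma\text{ works at }m\quad\Longrightarrow\quad\Gamma+C_0\text{ works at }n .
\]
Indeed, $O(\log\log n)$ iterations lead from $n$ to a bounded range of large integers.

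\medskip\noindent{\bf Step 1: Finding charged segments.}
Let $L=\lfloor n^{1/3}/2\rfloor$ and $a_0=\sqrt\alpha/2$. In the first half of the word, mark $N=\lfloor n/(2m+4L)\rfloor\asymp n^\alpha$ disjoint {\it slots}. Each slot consists of $L$ charges, then a {\it middle word} of length $m$, then $L$ more charges. A slot is {\it positive} if its middle word is $\Gamma$-foldable and has total charge in $[a_0s_m,2a_0s_m]$. {\it Negative} slots are defined likewise, with the opposite interval.

By Cram\'er's moderate deviation theorem, a slot is positive with probability at least $m^{-a_0^2/2+o(1)}-m^{-2}\ge n^{-\alpha/4}$, and the same holds for negative slots. For $n\ge n_0$, the following facts then hold together with probability at least $1-n^{-2}$.
\begin{itemize}
\item[(i)] There are at least $n^{2\alpha/3}$ slots of each sign.
\item[(ii)] $|\Omega_n|\le3s_n$, and $|\eta(k)|\le\log^2n$ for all $k<n$.
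\item[(iii)] For every set of slots, the word obtained by deleting them satisfies the inequality of Proposition~\ref{prop-core}(a).
\end{itemize}
Here (i) follows from Chernoff's bound, and (ii) fails with probability at most $n^{-4}$. For a fixed set of slots, the shortened word is i.i.d.\ and has length at least $n/2$. So (iii) fails with probability at most $2^N\exp(-(n/2)^\kappa)$.

Assume (i)--(iii). Pick slots of the sign of $\Omega_n$ one after another, and stop just before the sum of their middle charges would exceed $|\Omega_n|$ in modulus. The number $N'$ of chosen slots is at most $3s_n/(a_0s_m)\le Cn^{\alpha/2}$, so by (i) we do not run out of slots. Delete the chosen slots. The remaining word has total charge at most
\[
2a_0s_m+2N'L\log^2n=o(\sqrt n)
\]
in modulus. By (iii), it can be folded into a loop in $B(0,\rho r_n)$, whose local charges have $\ell^2$-norm at most $\sqrt{2\eps s_n}$, with $\P_0$-probability at least $e^{-(\chi+\eps)s_n}$. We call this loop the core.

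\medskip\noindent{\bf Step 2: Putting the slots back.}
Choose points $x_1,\dots,x_{N'}\in\Z^2$, at mutual distances larger than $2m^{1/3}$, and within distance $C\sqrt{N'}\,m^{1/3}\le Cn^{1/3-\alpha/12}$ of the origin. Let $y_i$ be the position of the core at the place where the $i$-th chosen slot was deleted. There we insert a fixed path of $L$ steps from $y_i$ to $x_i$, then a loop based at $x_i$ which folds the middle word, then a fixed path of $L$ steps back to $y_i$.

The connecting paths can be chosen to visit each site at most four times: follow a shortest route, make one straight excursion, and pause once if parity requires it. The resulting path lies in $\LL_n(n^{1/3})$, and it determines the core and the inserted loops.

The connecting paths cost a factor $5^{-2N'L}=e^{-o(s_n)}$. By the triangle inequality, their local charges have total norm at most $4N'\sqrt L\log^2n=o(\sqrt{s_n})$.

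Let $\Omega^{(i)}$ be the charge of the $i$-th middle word. We have $s_m\le|\Omega^{(i)}|/a_0$. So, for a constant $C_0$ depending only on $a_0$, this word folds within distance $m^{1/3}$ of $x_i$, with norm at most $(\Gamma+C_0)|\Omega^{(i)}|^{1/2}$, with probability at least $\exp(-(\Gamma+C_0)|\Omega^{(i)}|)$. These loops occupy disjoint balls, and $\sum_i|\Omega^{(i)}|\le|\Omega_n|$. Together they have norm at most $(\Gamma+C_0)|\Omega_n|^{1/2}$, and probability at least $\exp(-(\Gamma+C_0)|\Omega_n|)$.

We add the three norms and multiply the three probabilities. This shows that the word is $(\Gamma+C_0)$-foldable, for $n$ larger than a threshold which does not depend on $\Gamma$.
\end{proof}

\section{Proof of Theorem~\ref{theo-one}.}\label{sec-one}
In this section $d=1$, and constants may depend on $\beta$.

\subsection{On a subadditive cost}
For a word $w=(w_0,\dots,w_{m-1})$, let
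\[
F(w)=-\log\E_0\big[e^{-\beta\|q_m\|_2^2}\,\ind\{0\le S(k)<S(m)\text{ for all }k<m\}\big]\ge0 .
\]
Concatenating two such paths gives a path of the same kind, and the two parts occupy disjoint sets of sites. Hence $F(ww')\le F(w)+F(w')$. The straight path gives
\begin{equation}\label{straight}
F(w)\le m\log3+\beta\sum_kw_k^2 .
\end{equation}

\begin{lemma}\label{lem-bead}
There is $\kappa_1\in(0,1/24)$ such that, very likely as $m\to\infty$,
\begin{equation}\label{bead}
\max_{k<m}|\eta(k)|\le m^{1/24},\qquad F(\eta(0),\dots,\eta(m-1))\le m^{1/2-\kappa_1}+\Omega_m^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from the exponential moment of $\eta$. Let $L=\lfloor m^{1/3}\rfloor+1$. Take $L$ steps to the right, fold the next $m-2L$ monomers into a loop by Proposition~\ref{prop-core}(b), and take $L$ more steps to the right. Such a path is allowed in the definition of $F$. The local charges of the straight parts have squared norm at most $2Lm^{1/12}$. By Lemma~\ref{lem-hilbert}, the charge of the loop very likely differs from $\Omega_m$ by at most $m^{1/4}$. Hence $F\le C(m^{5/12}+m^{1/2-\kappa}+m^{-1/4}\Omega_m^2)$, and the lemma follows.
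\end{proof}

\subsection{Lower bound on $Z_n$}
Let $0=\sigma_0<\sigma_1<\cdots$ be the strict ascending ladder times of $k\mapsto\Omega_k$. The words $w_i=(\eta(k),\ \sigma_{i-1}\le k<\sigma_i)$ are i.i.d. The charge of $w_i$ is positive, and at most its last letter. Since $\eta$ is centered with finite variance, $Q(\sigma_1>m)\le C/\sqrt m$ (see \cite[Section XII.7]{feller}).

If $\sigma_1=m$ and \eqref{bead} holds, then $F(w_1)\le2m^{1/2-\kappa_1}$. When \eqref{bead} fails, we use \eqref{straight} and the Cauchy--Schwarz inequality. This gives
\[
E_Q[F(w_1)]\le2E_Q\big[\sigma_1^{1/2-\kappa_1}\big]+C\sum_mm\exp(-m^c/2)<\infty .
\]
By the strong law of large numbers, almost surely, for all large $i$,
\begin{equation}\label{slln}
F(w_1)+\dots+F(w_i)\le Ci,\qquad\Omega_{\sigma_i}\ge ci .
\end{equation}
Suppose that $\Omega_n>0$, and let $i$ be the first index with $\Omega_{\sigma_i}\ge\Omega_n$. Then $\sigma_i\le n$ and $\Omega_{\sigma_{i-1}}<\Omega_n$. By \eqref{slln}, the first $\sigma_i$ charges form a word of cost at most $C\Omega_n+O(1)$, where the last term is random but independent of $n$. The remaining word has total charge at most $\max_{k<n}|\eta(k)|$ in modulus.

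By the Borel--Cantelli lemma, almost surely for large $n$, this maximum is at most $\log^2n$, and every subword of $(\eta(k),k<n)$ of length $m\ge n^{1/4}$ satisfies \eqref{bead}. Shorter subwords are covered by \eqref{straight}. So the remaining word costs at most $2n^{1/2-\kappa_1}$. When $\Omega_n<0$, we apply the same argument to $-\eta$. By subadditivity, and with $\kappa=\kappa_1/2$, almost surely for large $n$,
\begin{equation}\label{one-LB}
|\Omega_n|\ge n^{1/2-\kappa}\quad\Longrightarrow\quad Z_n\ge e^{-C|\Omega_n|}.
\end{equation}

\subsection{About the range}
The estimate \eqref{anneal} holds in every dimension. It gives $E_Q\E_0[\exp(c_\beta|\RR_n|-\beta\|q_n\|_2^2)]\le1$. Almost surely, the inner expectation is thus at most $n^2$ for large $n$. Together with \eqref{conserve}, this gives for all $x>0$,
\[
Z_n(|\RR_n|\ge x)\le n^2e^{-c_\beta x},\qquad Z_n(|\RR_n|\le x)\le e^{-\beta\Omega_n^2/x}.
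\]
Assume $|\Omega_n|\ge n^{1/2-\kappa}$. The choice $x=|\Omega_n|$ gives the upper bound on $Z_n$ in \eqref{main-one}. For the range, take $x=C'|\Omega_n|$ in the first bound and $x=|\Omega_n|/C'$ in the second, with $C'$ large, and divide by \eqref{one-LB}. Finally, tightness follows from the central limit theorem for $\Omega_n$.\qed

\section{Appendix}
Two of the proofs below use a standard interpolation. Split each unit cube into its $d!$ Kuhn simplices. For $g\in\ell^2(\Z^d)$, let $\hat g$ be the continuous extension of $g$ which is affine on each simplex, and let $\tilde g(y)=g(\lfloor y\rfloor)$. On each simplex, the partial derivatives of $\hat g$ are increments of $g$ along edges. Summing over the simplices, we get
\begin{equation}\label{interp}
\|\nabla\hat g\|_2^2=(2d+1)\langle g,(1-p)g\rangle,\qquad\|\hat g-\tilde g\|_2\le C\|\nabla\hat g\|_2 .
\end{equation}

\subsection{Proofs of Lemmas~\ref{lem-hilbert} and \ref{lem-signs}}
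For real $a_k$ and $s\ge2$, Bernstein's inequality gives $\|\sum_k\eta(k)a_k\|_{L^s}^2\le Cs^2\sum_ka_k^2$. Expand the $y_k$ in an orthonormal basis, and use Minkowski's inequality in $L^{s/2}$. This bounds the $L^{s/2}$-norm of $\|\sum_k\eta(k)y_k\|^2$ by $Cs^2\sum_k\|y_k\|^2$. Markov's inequality, with $s$ a small multiple of $t$, proves Lemma~\ref{lem-hilbert}.

For Lemma~\ref{lem-signs}, assume $x\ge0$, and let $P_t$ be the law tilted by $e^{tX}$. For $0\le t\le1/A$, the mean of $X$ under $P_t$ is $\sum_ka_k\tanh(ta_k)\ge tv/2$, and its variance lies in $[v/3,v]$. We can thus choose $t\le2x/v\le1/A$ so that the mean is $x$. By the Berry--Esseen theorem, $P_t(|X-x|\le L)\ge(cL-CA)/\sqrt v$, with absolute constants. This is at least $1/\sqrt v$ for a large $L$. Since $E[e^{tX}]\ge1$, we obtain $P(|X-x|\le L)\ge e^{-t(x+L)}/\sqrt v$, as required.\qed

\subsection{Proof of Lemma~\ref{lem-loop}}
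The two lowest eigenvalues of $(2d+1)R^2(1-p_B)$ converge to those of $-\Delta$ in the unit ball. This follows from the min-max principle, by restricting smooth functions to the lattice in one direction, and by \eqref{interp} in the other. Moreover, the spectrum of $p_B$ lies above $-(2d-1)/(2d+1)$. This gives the asymptotics of $\mu$, and shows that the other eigenvalues have modulus at most $\mu(1-c/R^2)$.

Let $k_0=2\lceil R^2\rceil$. Then $\psi=\mu^{-k_0}p_B^{k_0}\psi$, with $\mu^{-k_0}\le C$. The bound $p^k\le Ck^{-d/2}$ and the Cauchy--Schwarz inequality give $\|\psi\|_\infty\le CR^{-d/2}$. By optional stopping for $|S|^2$, the exit time of $B$ from $z$ has mean at most $CR\delta(z)$. It therefore exceeds $k_0$ with probability at most $C\delta(z)/R$, and this gives the upper bound on $\psi$ in \eqref{psi}.

As $\|\psi\|_2=1$, it follows that $\psi\ge cR^{-d/2}$ on at least $cR^d$ sites, all with $\delta\ge cR$. We now use two classical facts (see \cite[Chapters 2, 5 and 6]{LL}). First, $p_B^{k_0}(x,y)\ge c'R^{-d}$ when $\delta(x),\delta(y)\ge cR$. Hence $\psi\ge cR^{-d/2}$ on $B(0,R/2)$. Second, the walk started at $z\in B$ hits $B(0,R/2)$ before leaving $B$ with probability at least $c\delta(z)/R$. Since $\psi$ is superharmonic in $B$, the lower bound in \eqref{psi} follows.

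The kernel $\hat p(x,y)=p_B(x,y)\psi(y)/(\mu\psi(x))$ is Markovian, and reversible with respect to $\psi^2$. The law $\P^t$ is that of its bridge from $0$ to $0$. By the spectral gap, for $k\ge\tau$,
\begin{equation}\label{mix}
\Big|\frac{\hat p^k(x,y)}{\psi^2(y)}-1\Big|\le\frac{e^{-ck/R^2}}{\psi(x)\psi(y)}\le R^{-2}.
\end{equation}
As $\P_0(\LL_t(R))=\mu^t\hat p^t(0,0)$, this proves (i). It also proves the first two claims of (ii), since $\hat p^2(x,y)\ge c$ for neighbours $x,y$.

For $k\le k_0$, we have $\hat p^k(z,z)\le C(1+k)^{-d/2}$. For $k\ge k_0$, the spectral theorem gives $\hat p^k(z,z)\le\hat p^{k_0}(z,z)\le CR^{-d}$. Thus, for $s\ge\tau$ and $x,z\in B$,
\begin{equation}\label{green}
\sum_{k\le s}\hat p^k(x,z)\le\sum_{k\le s}\hat p^k(z,z)\le CsR^{-d}.
\end{equation}
For $k\le\tau$, \eqref{mix} and reversibility give
\[
m_{t-k}(z)=m_k(z)\le2\hat p^k(0,z)\le CR^d\psi^2(z)\,\hat p^k(z,0).
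\]
Summing over $k\le\tau$ with \eqref{green} completes the proof of (ii). Finally, \eqref{green} and the strong Markov property show that, for the chain $\hat p$, the event in (iii) has probability at most $Ce^{-ca}$. We divide by $\hat p^t(0,0)\ge cR^{-d}$ to obtain (iii).\qed

\subsection{Proof of Lemma~\ref{lem-var}}
Let $\lambda(O)$ be the first Dirichlet eigenvalue of an open set $O\subset\R^d$ of finite volume. We use the quantitative Faber--Krahn inequality of Brasco, De Philippis and Velichkov~\cite{BDV}:
\begin{equation}\label{FK}
|O|^{2/d}\lambda(O)-\omega_d^{2/d}\lambda_d\ge c\,\inf\Big\{\frac{|O\triangle O'|^2}{|O|^2}:\ O'\text{ a ball with }|O'|=|O|\Big\}.
\end{equation}
Consider $(D_n,g_n)$, along a subsequence, with $\limsup\J_n(D_n,g_n)\le\chi$. It suffices to show that $\J_n(D_n,g_n)\to\chi$, and that $\|g_n-\varphi_{n,x(D_n)}\|_2\to0$. After a translation, we may assume $x(D_n)=0$.

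Let $h_n(y)=r_n^{d/2}\hat g_n(r_ny)$ and $\tilde D_n=r_n^{-1}(D_n+[0,1)^d)$. Put $t_n=(\log n)^{-1/8}$. By \eqref{interp}, $\|h_n\|_2\to1$ and $\|\ind_{\tilde D_n^c}h_n\|_2^2\le Ct_n^4$. Set $O_n=\{h_n>t_n\}$ and $U_n=(h_n-t_n)_+\in H_0^1(O_n)$. Then
\[
|O_n\setminus\tilde D_n|\le Ct_n^2,\qquad\|h_n-U_n\|_2^2\le t_n^2|\tilde D_n|+Ct_n^4\longrightarrow0 .
\]
Define $\rho_n$ by $|O_n|=\omega_d\rho_n^d$. By \eqref{interp} and \eqref{FK},
\[
\J_n(D_n,g_n)\ge\frac{\|\nabla U_n\|_2^2}{2d+1}+\frac{|\tilde D_n|}{d+2}\ge\frac{\lambda(O_n)}{2d+1}+\frac{|O_n|}{d+2}-o(1)\ge\Phi(\rho_n)-o(1).
\]
Since $\Phi\ge\chi$, we get $\J_n(D_n,g_n)\to\chi$, and each inequality above is asymptotically an equality. Thus $\rho_n\to\rho$ and $|O_n\triangle\tilde D_n|\to0$, while $\lambda(O_n)$ and $\|\nabla U_n\|_2^2$ both tend to $\lambda_d/\rho^2$.

By \eqref{FK}, $O_n$ differs from some ball of radius $\rho$ by a set of vanishing volume. The same holds for $\tilde D_n$. By the definition of $x(D_n)$, this ball may be taken centered at the origin; call it $O$. The sequence $U_n$ is bounded in $H^1(\R^d)$, and $|O_n\setminus O|\to0$. The Sobolev and H\"older inequalities then give $\|\ind_{O^c}U_n\|_2\to0$, and by Rellich's theorem $(U_n)$ is relatively compact in $L^2(\R^d)$. Any limit point is a nonnegative element of $H_0^1(O)$, with norm one and Dirichlet integral at most $\lambda_d/\rho^2$. It is therefore equal to $\varphi$. Hence $h_n\to\varphi$ in $L^2$. By \eqref{interp} and the uniform continuity of $\varphi$, this gives $\|g_n-\varphi_{n,0}\|_2\to0$.\qed

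\begin{thebibliography}{99}
\bibitem{AKT} M.~Ajtai, J.~Koml\'os, G.~Tusn\'ady, On optimal matchings. {\it Combinatorica} 4 (1984).
\bibitem{A-upper} A.~Asselah, Annealed upper tails for the energy of a polymer. arXiv:0812.0443.
\bibitem{A-lower} A.~Asselah, Annealed lower tails for the energy of a polymer. arXiv:0909.5291.
\bibitem{bana} W.~Banaszczyk, Balancing vectors and Gaussian measures of $n$-dimensional convex bodies. {\it Random Structures Algorithms} 12 (1998).
\bibitem{BDGL} N.~Bansal, D.~Dadush, S.~Garg, S.~Lovett, The Gram--Schmidt walk: a cure for the Banaszczyk blues. {\it Theory Comput.} 15 (2019). arXiv:1708.01079.
\bibitem{beck} J.~Beck, Roth's estimate of the discrepancy of integer sequences is nearly sharp. {\it Combinatorica} 1 (1981).
\bibitem{BHP} Q.~Berger, F.~den Hollander, J.~Poisat, Annealed scaling for a charged polymer in dimensions two and higher. {\it J. Phys. A} 51 (2018). arXiv:1708.06707.
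\bibitem{BK} M.~Biskup, W.~K\"onig, Long-time tails in the parabolic Anderson model with bounded potential. {\it Ann. Probab.} 29 (2001).
\bibitem{bolthausen} E.~Bolthausen, Localization of a two-dimensional random walk with an attractive path interaction. {\it Ann. Probab.} 22 (1994).
\bibitem{BDV} L.~Brasco, G.~De Philippis, B.~Velichkov, Faber--Krahn inequalities in sharp quantitative form. {\it Duke Math. J.} 164 (2015). arXiv:1306.0392.
\bibitem{CHPP} F.~Caravenna, F.~den Hollander, N.~P\'etr\'elis, J.~Poisat, Annealed scaling for a charged polymer. {\it Math. Phys. Anal. Geom.} 19 (2016). arXiv:1509.02204.
\bibitem{chen} X.~Chen, Limit laws for the energy of a charged polymer. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} 44 (2008).
\bibitem{DGH} B.~Derrida, R.~B.~Griffiths, P.~G.~Higgs, A model of directed walks with random self-interactions. {\it Europhys. Lett.} 18 (1992).
\bibitem{DV} M.~D.~Donsker, S.~R.~S.~Varadhan, On the number of distinct sites visited by a random walk. {\it Comm. Pure Appl. Math.} 32 (1979).
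\bibitem{feller} W.~Feller, {\it An Introduction to Probability Theory and Its Applications}, Vol.~II, 2nd ed. Wiley, 1971.
\bibitem{HSSZ} C.~Harshaw, F.~S\"avje, D.~Spielman, P.~Zhang, Balancing covariates in randomized experiments with the Gram--Schmidt walk design. {\it J. Amer. Statist. Assoc.} 119 (2024).
\bibitem{HJ} P.~G.~Higgs, J.-F.~Joanny, Theory of polyampholyte solutions. {\it J. Chem. Phys.} 94 (1991).
\bibitem{denH} F.~den Hollander, {\it Random Polymers}. Lecture Notes in Math. 1974, Springer, 2009.
\bibitem{HKW} Y.~Hu, D.~Khoshnevisan, M.~Wouts, Charged polymers in the attractive regime: a first order transition from Brownian scaling to four points localization. arXiv:1011.1452.
\bibitem{KK91} Y.~Kantor, M.~Kardar, Polymers with random self-interactions. {\it Europhys. Lett.} 14 (1991).
\bibitem{KK95} Y.~Kantor, M.~Kardar, Instabilities of charged polyampholytes. {\it Phys. Rev. E} 51 (1995).
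\bibitem{LL} G.~F.~Lawler, V.~Limic, {\it Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
\bibitem{poisat} J.~Poisat, Variational representation and estimates for the free energy of a quenched charged polymer model. arXiv:2502.18964.
\end{thebibliography}

\end{document}
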